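\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\Emb}{\mathsf{Emb}}
\newcommand{\Top}{\mathsf{Top}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
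\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{problem*}{Problem}

\begin{document}

\title[Torsion in diffeomorphism groups of discs]{Periodic localization and the torsion in diffeomorphism groups of discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every odd $d\geq 5$ and every prime $p$ the homotopy groups of the diffeomorphism group of the $d$-disc contain $p$-torsion of arbitrarily large order. The same holds for the diffeomorphism groups of spheres and spherical space forms of these dimensions, for the homeomorphism group of $\R^d$, and for the space of long knots in any dimension at least four. We show that Kontsevich's characteristic classes come from finite spectra, so that they survive $v_1$-periodic localization. A $p$-adic continuation argument then shows that this is incompatible with a bound on the torsion.
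\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The group $\Diff_\partial(D^d)$ of diffeomorphisms of the disc which fix a neighbourhood of the boundary is contractible for $d\leq 3$ \cite{Sma59,Hat83}. For $d\geq 5$ it is equivalent to $\Omega^{d+1}(\Top(d)/O(d))$, where $\Top(d)$ is the homeomorphism group of $\R^d$. It therefore measures the difference between two basic inputs of Weiss' orthogonal calculus \cite{Wei95}, the functors $V\mapsto BO(V)$ and $V\mapsto B\Top(V)$. Calculus and configuration space integrals have revealed a great deal about the rational homotopy groups of this group and its relatives, see e.g., \cite{Wat09,KRW21,KuRW25,GRW23,LM26}.

Much less is known about torsion. For a fixed $d$, pseudoisotopy theory reaches only finitely many degrees. Beyond them, torsion has been found by means of exotic spheres \cite{ABK72,BL74}, and Crowley, Schick and Steimle \cite{CSS18} obtained elements of order two in infinitely many degrees for each $d\geq 6$. These results leave the following question unanswered.

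\begin{problem*}
Fix $d$ and a prime $p$. Does a single power of $p$ annihilate all the $p$-torsion in $\pi_*\Diff_\partial(D^d)$?
\end{problem*}

For $O(d)$ such a power exists, by the theorems of James and Toda. For $\Diff_\partial(D^d)$ with $d\geq 4$, to our knowledge, the answer was not known for any pair $(d,p)$. An infinite supply of rational classes does not decide it: the homotopy groups of $BU$ have infinite total rank and no torsion.

\subsection*{Overview}
We solve the problem in all odd dimensions and at all primes.

\begin{thm*}[Corollary \ref{cor:manifolds}]
Let $d\geq 5$ be odd and let $p$ be a prime. For every $r\geq 1$ there are infinitely many $i$ such that $\pi_i\Diff_\partial(D^d)$ contains an element of order $p^r$.
\end{thm*}

Taggart \cite{Tag21} proposed to study an orthogonal functor through localizations other than rationalization, in particular through its nullification $P_W$ at a finite complex $W$. We also use a nullification, and take $W$ to be the suspended cofibre of an Adams self-map. If a space $Y$ maps to a finite stage of a tower, and that stage is a finite spectrum, then the map to the $K(1)$-localized stage factors through $P_WY$. The space $P_WY$ has periodic mod $p^j$ homotopy groups. This periodicity ties a rational class in one degree to the torsion in all much higher degrees, in the following way.

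\begin{thm*}[Theorem \ref{thm:criterion}]
For every prime $p$ and $e\geq 0$ there is an integer $n_0$ with the following property. Let $Y$ be a based space such that $p^e$ annihilates the $p$-torsion of $\pi_iY$ for all large $i$. If $Q$ is a finite spectrum and $n\geq n_0$, then every map $Y\to\Omega^\infty Q$ is zero on $\pi_n\otimes\Q$.
\end{thm*}

To prove it, we use the power maps of $\mathbb{C}P^\infty$ to place the iterated loop spaces of $P_WY$ in a family with two $p$-adic parameters. A bound on the torsion forces every homotopy class to extend analytically in these parameters. A finite spectrum has rational homotopy in only finitely many degrees, and an identity principle finishes the argument.

The geometric input is that the classes of Watanabe \cite{Wat09} are detected in finite spectra.

\begin{thm*}[Proposition \ref{prop:finite}]
Let $d\geq 5$ be odd. There is a map $Y\to\Diff_\partial(D^d)$ whose fibre has finite homotopy groups in high degrees, with $p$-torsion of bounded order, and which has the following property. For all large $k$, some map from $Y$ to the infinite loop space of a finite spectrum is non-zero on $\pi_{k(d-3)-1}\otimes\Q$.
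\end{thm*}

\subsection*{Applications}
We say that a space has \emph{no exponent at $p$} if, for every $r$, it has elements of order $p^r$ in infinitely many of its homotopy groups.

\subsubsection*{Other manifolds}
The result for discs spreads to spheres, lens spaces, projective spaces $\R P^d$ and all compact codimension zero submanifolds of $\R^d$.

\begin{thm*}[Corollaries \ref{cor:manifolds} and \ref{cor:top}]
Let $d\geq 5$ be odd, and let $M$ be a compact connected oriented smooth $d$-manifold with a finite cover that embeds smoothly in $S^d$. Then $\Diff_\partial(M)$ has no exponent at any prime. Neither does $\Top(d)$.
\end{thm*}

\subsubsection*{Long knots}
For spaces of knots, functor calculus supplies the finite spectra directly. This gives examples in every dimension, including dimension four.

\begin{thm*}[Theorem \ref{thm:knots} and Corollary \ref{cor:solid}]
For every $d\geq 4$, the spaces $\Emb_\partial(D^1,D^d)$ and $\Diff_\partial(S^{d-2}\times D^2)$ have no exponent at any prime.
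\end{thm*}

We do not settle the problem for discs of even dimension, see Remark \ref{rem:even}. Our argument also gives no bound on the first degree in which an element of order $p^r$ appears.

\subsection*{Relation to other work}
The idea of passing to the $W$-periodic replacement before using a tower also appears in \cite{Tag21}. We do not need the model structures constructed there. The properties of this replacement are due to Bousfield \cite{Bou94,Bou01} and Kuhn \cite{Kuh08}, and we follow the account of Heuts \cite{Heu21}.

Torsion of large order was produced from $K$-theory by Gray \cite{Gra69} for spheres, and by Selick \cite{Sel83} and Boyde \cite{Boy21} for certain suspensions. That work belongs to the circle of ideas around Moore's conjecture, whose statement is recalled in \cite{Eld26}. Our two parameters are modelled on the two Adams operations in Bousfield's description of the $v_1$-periodic homotopy of $H$-spaces \cite{Bou99}.

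The characteristic classes are Kontsevich's \cite{Kon94}, and their non-triviality is Watanabe's theorem. The cycle of Lemma \ref{lem:cycle} follows the construction of Kuperberg and Thurston \cite{KT99}, see also \cite{Les04,Che23}. What we add is the use of this cycle to define a map to a finite spectrum.

\subsection*{Conventions}
Spaces are based, the homology of a space is reduced, and limits and colimits are homotopy invariant. We do not distinguish a space from its suspension spectrum when the context is stable, and $F(-,-)$ denotes the function spectrum. We write $K$ for $p$-complete complex $K$-theory, $L$ for $K(1)$-localization, and $K^\vee_*X=\pi_*L(K\wedge X)$.

A constant is \emph{universal} if it depends only on $p$. A homomorphism is a \emph{$p^c$-isogeny} if $p^c$ annihilates its kernel and cokernel. From Subsection \ref{ss:stable} to the end of Part 1, spaces and spectra are $p$-local. There we write $\widehat H_iE=\pi_i(H\Z\wedge E)^\wedge_p$.

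\part{Exponents and periodic localization}

\section{Periodic spaces}

\subsection{Exponents}

\begin{definition}
A space $Y$ has \emph{eventual exponent} $p^e$ if $p^e$ annihilates the $p$-primary torsion of $\pi_iY$ for all large $i$. It is \emph{small} if it has an eventual exponent at $p$ and $\pi_iY$ is finite for all large $i$.
\end{definition}

Thus $Y$ has no exponent at $p$ precisely when it has no eventual exponent.

\begin{lem}\label{lem:small}
If two terms of a fibre sequence are small, then so is the third. If one term is small, then either both of the other terms have an eventual exponent or neither does.
\end{lem}
\begin{proof}
The first claim follows from the long exact sequence. For the second, the long exact sequence relates the high homotopy groups of the other two terms by homomorphisms with finite kernels and cokernels, whose $p$-parts have bounded exponent. The induced homomorphisms of torsion subgroups have the same property.
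\end{proof}

\begin{ex}\label{ex:small}
Spheres are small at every prime, by Serre's finiteness theorem and \cite{Jam57,Tod56}. Hence so are their iterated loop spaces and the groups $O(d)$. By induction over the cells, so is the space of maps from a finite complex to a sphere or to $O(d)$ which extend a given map on a subcomplex.
\end{ex}

\subsection{Two stable estimates}\label{ss:stable}

\begin{lem}\label{lem:hurewicz}
For each $r\geq 0$ there is a constant $c$, depending only on $p$ and $r$, such that for every $a$-connective spectrum $E$ and $i\leq a+r$ the Hurewicz maps $\pi_iE\to H_iE$ and $\pi_iE^\wedge_p\to\widehat H_iE$ are $p^c$-isogenies.
\end{lem}
\begin{proof}
The fibre of $E\to H\Z\wedge E$ is $I\wedge E$, where $I$ is connected and has finite homotopy groups. By the Atiyah--Hirzebruch spectral sequence, the product of the orders of $\pi_1I,\dots,\pi_rI$ annihilates $\pi_i(I\wedge E)$ for $i\leq a+r$. These groups are then unchanged by $p$-completion.
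\end{proof}

\begin{lem}\label{lem:descent}
Let $X$ be a spectrum.
\begin{enumerate}
\item If $4$ annihilates $K^\vee_*X$, then a universal power of $p$ annihilates the identity map of $LX$.
\item If $K_*(X;\Z/p)$ is finite in each degree, then so is $\pi_*(LX\wedge\bS/p^j)$ for every $j$.
\end{enumerate}
\end{lem}
\begin{proof}
For $p$ odd, $LX$ is the fibre of a self-map of $L(K\wedge X)$, and for $p=2$ it is the fibre of a self-map of $L(KO\wedge X)$ \cite{Bou79}. Since $KO\wedge C\eta\simeq KU$ and $\eta^3=0$ in $\pi_*KO$, in both cases $LX$ is built from $L(K\wedge X)$ by a fixed finite number of shifts, cofibres and retracts. This proves (2). In (1), the universal coefficient sequence for $K$-modules shows that $16$ annihilates the identity of $L(K\wedge X)$, and the claim follows.
\end{proof}

\subsection{The periodic replacement}\label{ss:periodic}
Fix $j\geq 3$. Choose a Moore space $M=S^{q_0}\cup_{p^j}e^{q_0+1}$ with a $v_1$-self-map $v\colon\Sigma^sM\to M$, which exists for $q_0$ large \cite{HS98}. Let $W$ be the suspension of the cofibre of $v$. It is a finite complex of type $2$.

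A space $X$ is \emph{$W$-null} if $\Map_*(W,X)$ is contractible. Since $W$ is $K(1)$-acyclic, the infinite loop space of any $K(1)$-local spectrum is $W$-null. For a loop space $Z$ we write $Z\{p^j\}$ for the fibre of the $p^j$-th power map.

\begin{definition}
A \emph{periodic replacement} of $Y$ is a map $Y\to\widehat Y$ to a $W$-null space which induces an isomorphism on $v^{-1}\pi_*(-;\Z/p^j)$.
\end{definition}

\begin{thm}[Bousfield, Kuhn]\label{thm:periodic}
\leavevmode
\begin{enumerate}
\item If $Y$ is simply connected, then the nullification $Y\to P_WY$ is a periodic replacement.
\item Let $Y\to\widehat Y$ be a periodic replacement, let $q\geq q_0+2$, and put $Z=\Omega^q\widehat Y$. Then $Z\{p^j\}\simeq\Omega^\infty\bT$ for a $K(1)$-local spectrum $\bT$, and the map $(\Omega^qY)\{p^j\}\to Z\{p^j\}$ is an isomorphism on $v^{-1}\pi_*(-;\Z/p^j)$.
\end{enumerate}
\end{thm}
\begin{proof}
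Part (1) is \cite[4.6]{Bou01}, see also \cite[\S3.1]{Heu21}. For (2), we have $Z\{p^j\}=\Map_*(\Sigma^{q-q_0}M,\widehat Y)$. As $\widehat Y$ is $W$-null, $v$ induces an equivalence from this space to its $s$-fold loop space. It is therefore the zeroth space of the telescopic spectrum of $v$, which is $T(1)$-local by \cite[Theorem 4.2]{Kuh08}. At height one, $T(1)$-local spectra are $K(1)$-local \cite{Bou79,Mah81,Mil81}. The last claim follows from the five lemma.
\end{proof}

\section{Interpolation of loop spaces}

\subsection{Koszul constructions}
Let $\bS[A,B]=\Sigma^\infty_+\mathbb{N}^2$ be the $E_\infty$-ring whose modules are spectra with an action of $\mathbb{N}^2$, and let $R=\Z_{(p)}[A,B]$ be its homology. For $z=(a,b)\in\Z^2$, let $\kappa_z$ be the tensor product over $\bS[A,B]$ of the cofibres of $A-a$ and $B-b$. It has four free cells, of dimensions $0,1,1,2$, and $H\Z\wedge\kappa_z$ is the Koszul resolution of $R/z=R/(A-a,B-b)$. For a module $E$ we put
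\[
E_z=E\otimes_{\bS[A,B]}\kappa_z,\qquad E^z=\Hom_{\bS[A,B]}(\kappa_z,E).
\]
There is a projection $E^z\to E$. Since $\kappa_z$ is finite, $F(E,\bT)_z\simeq F(E^z,\bT)$ for every spectrum $\bT$.

Let $\ell=5$ if $p=2$, and let $\ell$ be a positive primitive root modulo $p^2$ otherwise. Then $\ell$ topologically generates $\Z_p^\times/\{\pm1\}$. We put $z_k=(p^k,\ell^k)$.

\subsection{Spheres inside projective space}
The multiplicative monoid of integers acts on the circle group $T$ by power maps, and the inclusion $\Sigma T\to BT=\mathbb{C}P^\infty$ is equivariant. Let $P$ be the suspension of the based homotopy orbit space of $\{\pm1\}$ acting on $BT$. We let $A$ and $B$ act through the integers $p$ and $\ell$.

The Hopf construction $\Sigma(G\wedge G)\to\Sigma G$ is natural in the topological abelian group $G$. Iterating it for $G=BT$ gives equivariant maps
\[
\sigma_k\colon S_k=\Sigma(\Sigma T)^{\wedge k}\longrightarrow\Sigma BT\longrightarrow P .
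\]
Here $S_k$ is a sphere of dimension $2k+1$, on which $A$ and $B$ have degrees $p^k$ and $\ell^k$.

The spectrum $S_k^{z_k}$ has free homology, in degrees $2k-1$, $2k$ and $2k+1$, and the projection to $S_k$ is an isomorphism on $H_{2k+1}$. The only obstruction to the top class being spherical has coefficients in $\pi_1\bS$. We may therefore choose a map $\iota_k\colon S^{2k+1}\to S_k^{z_k}$ whose projection to $S_k$ has degree $2$. Let $s_k\colon S^{2k+1}\to P^{z_k}$ be its composite with $\sigma_k$.

\begin{lem}\label{lem:koszul}
Let $k\geq 2$ be even.
\begin{enumerate}
\item If $z\equiv(0,\ell^k)$ modulo $p$, then $K_*(P^z;\Z/p)$ is free of rank one over $K_*/p$.
\item The $K^\vee$-homology of the cofibre of $s_k$ is annihilated by $4$.
\end{enumerate}
\end{lem}
\begin{proof}
Pairing with the powers of the canonical line bundle identifies $K_0^\vee BT$ with the continuous functions $g\colon\Z_p\to\Z_p$ which vanish at $0$, and $K_1^\vee BT=0$. The bottom cell is the function $x$, the Pontryagin product is the pointwise product, and an integer $a$ sends $g(x)$ to $g(ax)$.

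Modulo $p$ we obtain the compactly supported locally constant functions on $\Z_p\setminus\{0\}$. These form a free module over $\mathbb{F}_p[\pm1]$, so the homotopy orbit spectral sequence collapses. It follows that $K_0^\vee P=0$, that $K_1^\vee P$ is the module $C$ of even functions vanishing at $0$, and that $\Sigma BT\to P$ induces $g\mapsto g(x)+g(-x)$. In particular $\sigma_k$ sends a generator to $\pm2x^k$.

The operator $A$ is surjective on $C/p$. Its kernel consists of the locally constant functions on $\Z_p^\times/\{\pm1\}$. After dividing these functions by $x^k$, the operator $B-\ell^k$ becomes a unit multiple of the difference operator for the generator $\ell$. The kernel of the difference operator consists of the constants. It is surjective, because the partial sums of a function of period $r$ have period $pr$. This proves (1), and shows that $P^z\to P$ is injective on $K_*(-;\Z/p)$.

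For $z=z_k$ it follows that $K^\vee_*P^{z_k}$ is free of rank one, and embeds in $K^\vee_*P$ as a saturated submodule. The map $s_k$ sends a generator to $\pm4x^k$, and $x^k$ is non-zero modulo $p$. This proves (2).
\end{proof}

\subsection{The comparison map}
We want to treat a few homotopy groups of a mapping space stably. The numbers below are chosen only to leave ample room. For a space $Z$, put
\begin{align*}
\bE(Z)&=\tau_{\leq 50}\,\Sigma^\infty\tau_{\geq 30}\Map_*(P,Z),\\
\bG_k(Z)&=\Sigma^{-2k-1}\tau_{\leq 2k+51}\,\Sigma^\infty\tau_{\geq 2k+31}Z .
\end{align*}
Then $\bE(Z)$ is an $\bS[A,B]$-module. By the Freudenthal theorem, for $30\leq i\leq 50$ we have $\pi_i\bE(Z)=\pi_i\Map_*(P,Z)$ and $\pi_i\bG_k(Z)=\pi_{i+2k+1}Z$. Both functors preserve finite products.

The Postnikov section of $Z$ in degrees $2k+31$ to $2k+51$ is naturally the infinite loop space of $\Sigma^{2k+1}\bG_k(Z)$. Hence
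\[
\tau_{\leq 50}\,\Sigma^\infty\tau_{\geq 30}\Map_*(S_k,Z)\simeq F(S_k,\Sigma^{2k+1}\bG_k(Z)),
\]
naturally in $Z$ and in self-maps of $S_k$. We obtain a natural map
\[
\gamma_k\colon\bE(Z)_{z_k}\xrightarrow{\ \sigma_k^*\ }F(S_k^{z_k},\Sigma^{2k+1}\bG_k(Z))\xrightarrow{\ \iota_k^*\ }\bG_k(Z).
\]

\begin{lem}\label{lem:window}
Let $\kappa$ be a finite $\bS[A,B]$-module with cells in dimensions $0$ to $3$, and let $34\leq i\leq 50$.
\begin{enumerate}
\item If $Z=\Omega^\infty\bT$, then $\pi_i(\bE(Z)\otimes\kappa)\cong[\Sigma^i\Hom(\kappa,P),\bT]$, naturally in $\kappa$. The map $\gamma_k$ is obtained from $s_k^*\colon F(P^{z_k},\bT)\to F(S^{2k+1},\bT)$ by the same truncations.
\item For $Z=\Omega X$ there are maps
\[
\Sigma\bE(Z\{p^j\})\to\bE(Z)/p^j,\qquad\Sigma\bG_k(Z\{p^j\})\to\bG_k(Z)/p^j ,
\]
which are natural in $X$ and compatible with $\gamma_k$. The first is a module map, and is an isomorphism on $\pi_i(-\otimes\kappa)$. The second is an isomorphism on $\pi_i$ and on $\pi_i(-\wedge\bS/p^j)$.
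\end{enumerate}
\end{lem}
\begin{proof}
In (1) we have $\bE(Z)=\tau_{\leq50}\tau_{\geq30}F(P,\bT)$, and similarly for $\bG_k$. The truncations do not affect $\pi_i(-\otimes\kappa)$ in the stated range.

For (2), a product-preserving functor to a stable $\infty$-category carries the $p^j$-th power map of a loop space to multiplication by $p^j$, compatibly with natural transformations. Applying $\bE$ and $\bG_k$ to the fibre sequence $Z\{p^j\}\to Z\to Z$ therefore gives the maps. By the long exact sequence, their cofibres have homotopy only in degrees $30$ and $52$.
\end{proof}

For the rest of this section $Y\to\widehat Y$ is a periodic replacement, $q\geq q_0+2$, and $Z=\Omega^q\widehat Y$. We write $Z\{p^j\}=\Omega^\infty\bT$ as in Theorem \ref{thm:periodic}.

\begin{prop}\label{prop:isogeny}
There is a universal constant $c_1$ such that, if $j>c_1$ and $k\geq2$ is even, then $\gamma_k\colon\widehat H_i(\bE(Z)_{z_k})\to\widehat H_i\bG_k(Z)$ is a $p^{c_1}$-isogeny for $39\leq i\leq 41$.
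\end{prop}
\begin{proof}
Let $N$ be the fibre of $\gamma_k$, and let $D$ be the cofibre of $s_k$. Lemma \ref{lem:window} gives $\pi_i(N/p^j)\cong\pi_{i-1}F(D,\bT)$ for $36\leq i\leq 45$. Since $\bT$ is $K(1)$-local, Lemmas \ref{lem:koszul} and \ref{lem:descent} show that these groups are annihilated by $p^c$ for a universal $c$.

Put $G=\pi_iN^\wedge_p$. Then $G/p^j$ embeds in $\pi_i(N/p^j)$, so $p^cG\subseteq p^jG$. If $j>c$, this makes $p^cG$ a $p$-divisible subgroup of $G$. A homotopy group of a $p$-complete spectrum admits no non-zero map from $\Z[1/p]$, so $p^cG=0$. Thus the $p$-completion of $\gamma_k$ is a $p^c$-isogeny on $\pi_i$ for $37\leq i\leq 45$. Now apply Lemma \ref{lem:hurewicz}.
\end{proof}

\subsection{Lifting cycles}\label{ss:lifting}
Fix an even integer $m\geq j$, and put $z_*=(0,\ell^m)$. Let $h=(p-1)p^{j-1}$ if $p$ is odd, and $h=2^{j-2}$ if $p=2$. Then $h$ is even and $\ell^h-1$ has $p$-adic valuation $j$. We call $k$ \emph{admissible} if $k\in m+h\mathbb{N}$. For such $k$ we have $z_k\equiv z_*$ modulo $p^j$.

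Represent $H\Z\wedge\bE(Z)$ by a bounded below complex of free $R$-modules. Tensor it over $R$ with the Koszul complex at $z=(a,\ell^m+t)$, and $p$-complete in each degree. The result is a graded $p$-complete torsion-free $\Z_p$-module $V_*=V_*(Z)$, independent of $z$, with a differential
\[
D(z)=D_0+aD_1+tD_2 .
\]
Its homology is $\widehat H_*(\bE(Z)_z)$. For all $z\equiv z_*$ modulo $p^j$ the complexes $V_*/p^j$ coincide. They compute the derived tensor product of $H\Z\wedge\bE(Z)$ with $\overline R=R/(z_*,p^j)$.

\begin{prop}\label{prop:lifting}
There is a universal constant $c_2$ with the following property. Suppose that $j>c_1$ and that $Y$ has eventual exponent $p^e$. Let $i\in\{40,41\}$, and let $u\in V_i$ satisfy $D_0u\in p^jV_{i-1}$. Then for all sufficiently large admissible $k$ there is a $D(z_k)$-cycle congruent to $p^{e+c_2}u$ modulo $p^j$.
\end{prop}
\begin{proof}
Let $c$ be a universal constant large enough for each use of Lemma \ref{lem:hurewicz} below. The element $u$ defines a class $[u]\in H_i(V_*/p^j)$. By Lemma \ref{lem:window}, $p^c[u]$ is the Hurewicz image of some
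\[
\tilde u\in\pi_i(\bE(Z)_{z_*}/p^j)\cong\pi_{i-1}\bE(Z\{p^j\})_{z_*}\cong[\Sigma^{i-1}P^{z_*},\bT].
\]
Consider the induced homomorphism
\[
\tilde u_*\colon\pi_*(\Sigma^{i-1}LP^{z_*}\wedge\bS/p^j)\longrightarrow\pi_*(\bT\wedge\bS/p^j).
\]
Its source is finite in each degree by Lemmas \ref{lem:koszul} and \ref{lem:descent}, and $v$ acts bijectively on it. So in positive degrees the image consists of the $v$-power multiples of finitely many classes. By Theorem \ref{thm:periodic}, each of these classes has a $v$-power multiple which comes from $(\Omega^qY)\{p^j\}$. We conclude:
\begin{itemize}
\item[$(*)$] in all sufficiently high degrees, the image of $\tilde u_*$ is contained in the image of $\pi_*((\Omega^qY)\{p^j\};\Z/p^j)$.
\end{itemize}

Let $k$ be admissible. The spectrum $\Hom(\kappa_{z_*},\kappa_{z_k}\wedge\bS/p^j)$ is $(-2)$-connective, and its zeroth homology is $\Hom_R(R/z_*,\overline R)$. By Lemma \ref{lem:hurewicz} there is a module map
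\[
\alpha_k\colon\kappa_{z_*}\longrightarrow\kappa_{z_k}\wedge\bS/p^j
\]
which induces $p^c$ times the projection $R/z_*\to\overline R$. Apply $\alpha_k$ and then $\gamma_k$ to $\tilde u$. This gives a class
\[
y_k\in\pi_{i-1}(\bG_k(Z\{p^j\})\wedge\bS/p^j)=\pi_{2k+i}(\bT\wedge\bS/p^j).
\]
By Lemma \ref{lem:window}(1), $y_k$ is the image under $\tilde u_*$ of the element of $\pi_{2k+1}(P^{z_*}\wedge\bS/p^j)$ determined by $s_k$ and $\alpha_k$. So by $(*)$, for $k$ large, $y_k$ comes from $(\Omega^qY)\{p^j\}$.

Use Lemma \ref{lem:window}(2) to view $y_k$ in $\pi_i(\bG_k(Z)\wedge\bS/p^j\wedge\bS/p^j)$. Apply the Hurewicz map, followed by the multiplication of $\Z/p^j$. By the choice of $\tilde u$ and $\alpha_k$, the result is
\[
p^{2c}\gamma_k[u]\in H_i(\bG_k(Z);\Z/p^j).
\]
By naturality, this class comes from $H_i(\bG_k(\Omega^qY);\Z/p^j)$. Its integral Bockstein therefore comes from the torsion subgroup of $H_{i-1}\bG_k(\Omega^qY)$. We have $\pi_{i-1}\bG_k(\Omega^qY)=\pi_{2k+q+i}Y$, so for $k$ large Lemma \ref{lem:hurewicz} shows that $p^{e+2c}$ annihilates this torsion subgroup.

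Put $c_2=4c+c_1$. By Proposition \ref{prop:isogeny}, $p^{e+c_2}$ annihilates the Bockstein of $[u]$ in the homology of $(V_*,D(z_k))$. This means that $p^{e+c_2}p^{-j}D(z_k)u=D(z_k)w$ for some $w\in V_i$. Then $p^{e+c_2}u-p^jw$ is the required cycle.
\end{proof}

\section{Analytic continuation}

\subsection{Families of linear maps}
We keep the integers $j$ and $m$, and use the coordinates $(a,t)$ of Subsection \ref{ss:lifting} on the disc $\Delta=p^j\Z_p\times p^j\Z_p$. For admissible $k$ the point $z_k$ lies in $\Delta$, with coordinates $a_k=p^k$ and $t_k=\ell^k-\ell^m$. A function from $\Delta$ to a $p$-adic Banach space is \emph{analytic} if it is given by a single power series in $a$ and $t$ which converges on $\Delta$.

\begin{lem}\label{lem:identity}
Let $\Psi$ be a non-zero analytic function on $\Delta$. There are an integer $r\geq0$ and a sequence of admissible $k\to\infty$ along which $a_k^{-r}\Psi(z_k)$ converges to a non-zero limit. In particular, an analytic function which vanishes at $z_k$ for all large admissible $k$ is zero.
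\end{lem}
\begin{proof}
Write $\Psi=a^r(\Psi_0(t)+a\Psi_1(a,t))$, with $\Psi_0\neq0$ and $\Psi_1$ analytic, hence bounded. Choose $t\in p^j\Z_p$ with $\Psi_0(t)\neq0$. Since $\ell^h$ topologically generates $1+p^j\Z_p$, there is a sequence of admissible $k\to\infty$ with $t_k\to t$. Along it $a_k\to0$, and the limit is $\Psi_0(t)$.
\end{proof}

\begin{prop}\label{prop:rank}
Let $V$ and $V'$ be $p$-complete torsion-free $\Z_p$-modules, let $D(z)=D_0+aD_1+tD_2$ with $D_0,D_1,D_2\in\Hom(V,V')$, and let $0\leq f<j$. Suppose that for every $u\in V$ with $D_0u\in p^jV'$, and all sufficiently large admissible $k$, the kernel of $D(z_k)$ contains an element congruent to $p^fu$ modulo $p^j$. Then, after inverting $p$:
\begin{enumerate}
\item every element of $\ker D(z_m)$ is the value at $z_m$ of an analytic function $\xi$ with $D(z)\xi(z)=0$ for all $z\in\Delta$; and,
\item there is an analytic family $\rho(z)$ of bounded linear maps from $V'$ to a Banach space such that $\ker\rho(z)=\operatorname{im}D(z)$ for all $z\in\Delta$.
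\end{enumerate}
\end{prop}
\begin{proof}
A basis of $V/p$ or $V'/p$ lifts to a topological basis. We can therefore split off a block on which $D_0$ is an isomorphism, leaving a block which is divisible by $p$. Divide the latter by $p$ and repeat, $j$ times in all. This gives decompositions $V=V_1\oplus V_2$ and $V'=V_1'\oplus V_2'$ in which $D_0$ is diagonal, its first block has an inverse in $p^{1-j}\Hom(V_1',V_1)$, and its second block is divisible by $p^j$. Write
\[
D(z)=\begin{pmatrix}\alpha(z)&\beta(z)\\ \gamma(z)&\delta(z)\end{pmatrix}.
\]
The geometric series shows that $\alpha$ has an analytic inverse on $\Delta$. Put $\Psi=\delta-\gamma\alpha^{-1}\beta$. A vector $(y',y'')$ lies in $\ker D(z)$ if and only if $y'=-\alpha^{-1}\beta y''$ and $\Psi(z)y''=0$.

We claim that $\Psi=0$. If not, then by Lemma \ref{lem:identity} the operators $a_k^{-r}\Psi(z_k)$ converge in norm, along some sequence, to an operator $b\neq0$. The valuation is discrete, so there is a $u\in V_2$ with $\|bu\|=\|b\|$. Since $D_0u\in p^jV'$, the hypothesis gives elements of $\ker D(z_k)$ with second components $y_k''=p^fu+p^jw_k$, where $w_k\in V_2$. As $\Psi(z_k)y_k''=0$, we have $by_k''\to0$. But $f<j$ implies that $\|by_k''\|=p^{-f}\|b\|$ for every $k$. This is a contradiction.

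For (1), take $\xi(z)=(-\alpha(z)^{-1}\beta(z)y'',y'')$, where $y''$ is the second component of the given element. For (2), take $\rho(z)(w',w'')=w''-\gamma(z)\alpha(z)^{-1}w'$.
\end{proof}

\subsection{A criterion for unbounded torsion}

\begin{thm}\label{thm:criterion}
For every prime $p$ and $e\geq0$ there is an integer $n_0$ with the following property. If $Y$ has eventual exponent $p^e$, $Q$ is a finite spectrum and $n\geq n_0$, then every map $Y\to\Omega^\infty Q$ is zero on $\pi_n\otimes\Q$.
\end{thm}
\begin{proof}
Choose $j\geq3$ with $j>c_1$ and $j>e+c_2$, and choose $q_0$ and $W$ as in Subsection \ref{ss:periodic}. These depend only on $p$ and $e$. There is an $n_0$ such that every $n\geq n_0$ can be written as
\[
n=41+q+2m,\qquad q\geq q_0+2,\qquad m\geq j\text{ even}.
\]

Suppose that $x\in\pi_nY$ has non-torsion image in $\pi_nQ$. Since $Q$ is finite, we can compose with a map $Q\to S^n$ and assume that $Q=S^n$. We may also assume that $Y$ is simply connected and $p$-local. As $\Omega^\infty LS^n$ is $W$-null, we obtain maps
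\[
Y\longrightarrow P_WY\longrightarrow\Omega^\infty LS^n\longrightarrow U=\Omega^\infty\Sigma^nK,
\]
and the image of $x$ in $\pi_nU=\Z_p$ is non-zero.

Both $Y\to P_WY$ and the identity of $U$ are periodic replacements of spaces with eventual exponent $p^e$. Put $Z=\Omega^qP_WY$, $V_*=V_*(Z)$ and $V'_*=V_*(\Omega^qU)$. The map $P_WY\to U$ induces a map $\varphi\colon V_*\to V_*'$ which commutes with $D(z)$ for every $z$. By Proposition \ref{prop:lifting}, we may apply Proposition \ref{prop:rank} with $f=e+c_2$ to the two families
\[
V_{40}\to V_{39}\qquad\text{and}\qquad V'_{41}\to V'_{40}.
\]

Now invert $p$. By Proposition \ref{prop:isogeny} and Lemma \ref{lem:hurewicz}, for admissible $k$ the map $\gamma_k$ identifies $H_{40}(V_*,D(z_k))$ with $\pi_{40}\bG_k(Z)^\wedge_p$. The same holds for $V'_*$, compatibly with $\varphi$. Since $\pi_{40}\bG_m(Z)=\pi_nP_WY$, the class $x$ is represented by a $D(z_m)$-cycle in $V_{40}$. Extend this to an analytic family of cycles $\xi(z)$. Let $\rho(z)$ be an analytic family of maps on $V'_{40}$ whose kernels are the boundaries.

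The groups $\pi_iLS^n$ are finite for $i>n$. So for large $k$ the map $\bG_k(Z)\to\bG_k(\Omega^qU)$ factors through a spectrum with finite homotopy groups, and $\varphi\xi(z_k)$ is a boundary. Thus the analytic function $\rho(z)\varphi\xi(z)$ vanishes at $z_k$ for all large admissible $k$. By Lemma \ref{lem:identity} it vanishes at $z_m$. This says that $x$ maps to zero in $\pi_nU\otimes\Q$, which is a contradiction.
\end{proof}

\begin{ex}
The finiteness of $Q$ cannot be dropped, as the identity map of $\Omega^\infty ku$ shows. The dependence of $n_0$ on $e$ cannot be dropped either, since $S^n$ has an exponent and maps to $\Omega^\infty\Sigma^\infty S^n$.
\end{ex}

\part{Applications}

\section{Diffeomorphisms of discs}

Throughout this section $d\geq5$ is odd. We model $\Diff_\partial(D^d)$ by the group $\cD$ of diffeomorphisms of $\R^d$ which are supported in the unit disc.

\subsection{Kontsevich's classes}
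We recall the construction from \cite{Kon94,KT99,Wat09}. Let $C_n$ be the Fulton--MacPherson compactification of the space of $n$ ordered points in $\R^d=S^d\setminus\{\infty\}$. It is a compact semialgebraic manifold with corners, of dimension $nd$, on which $\cD$ acts. It has two kinds of codimension one faces, indexed by sets $A$ of points.
\begin{enumerate}
\item For $|A|\geq2$, the points of $A$ collide on the face $F_A$. An interior point of this face consists of a configuration in which $A$ is contracted to one point, and a configuration $(y_a)_{a\in A}$ in $\R^d$ up to translation and scaling.
\item For $|A|\geq1$, the points of $A$ go to infinity on the face $F_A^\infty$. An interior point consists of a configuration of the remaining points, and a configuration of $A$ in $\R^d\setminus\{0\}$ up to scaling.
\end{enumerate}
The projections $\pi_{ab}\colon C_n\to C_2$ are $\cD$-equivariant. They and the Gauss map $\theta\colon C_2\to S^{d-1}$, which records the direction from the first point to the second, are smooth and semialgebraic.

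Let $\cF$ be the space of framings, that is, of smooth maps $\tau\colon\R^d\to GL_d(\R)$ which are the identity outside the unit disc. A framing determines a map $\phi_\tau\colon\partial C_2\to S^{d-1}$. On the faces at infinity $\phi_\tau=\theta$. On the diagonal face it sends a direction $y$ at the point $x$ to the direction of $\tau(x)y$. For $g\in\cD$, the restriction of $\theta g$ to $\partial C_2$ is $\phi_{Dg}$.

The homotopy fibre $\cD^{\mathrm{fr}}$ of the derivative $\cD\to\cF$ is the loop space of the classifying space for framed disc bundles. For such a bundle $E$, let $C_n(E)$ be the associated bundle with fibre $C_n$. A \emph{propagator} is a closed $(d-1)$-form $\omega$ on $C_2(E)$ which changes sign when the two points are exchanged, and which equals $\phi_\tau^*\vol$ on the fibrewise boundary. Here $\vol$ is the rotation invariant volume form of total mass one.

\begin{definition}
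A \emph{labelled graph} of degree $k$ is a connected trivalent graph without loops, with vertex set $\{1,\dots,2k\}$, whose $3k$ edges are numbered and oriented. A \emph{weight system} of degree $k$ is a rational valued function $w$ on these graphs with the following properties.
\begin{enumerate}
\item It is unchanged by renumbering the edges. It changes sign when an edge is reversed or two vertices are transposed.
\item Suppose that vertices $a$ and $b$ are joined by exactly one edge. Then $w$ sums to zero over the six ways of attaching two of the four adjacent half-edges to $a$ and the other two to $b$.
\end{enumerate}
\end{definition}

These are the usual AS and IHX relations, written in terms of labellings, see e.g., \cite{KT99,CV03}. The Lie algebra $\mathfrak{so}_3$ gives a non-zero weight system in every degree \cite{BN95}. For example, its value on a necklace of $k$ double edges is $\pm3\cdot2^k$. For an edge $\varepsilon$ from $a$ to $b$ we write $\pi_\varepsilon=\pi_{ab}$.

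\begin{thm}[Kontsevich, Watanabe]\label{thm:watanabe}
Let $w$ be a weight system of degree $k\geq2$, and put $N=k(d-3)$. For a smooth framed disc bundle $E$ over $S^N$, the number
\[
\zeta_w(E)=\sum_\Gamma w(\Gamma)\int_{C_{2k}(E)}\ \bigwedge_{\varepsilon\in\Gamma}\pi_\varepsilon^*\omega
\]
does not depend on the propagator, and defines a homomorphism $\zeta_w\colon\pi_{N-1}\cD^{\mathrm{fr}}\to\R$. If $w\neq0$, then $\zeta_w\neq0$.
\end{thm}

The first statement is from \cite{Kon94}. The second is the main theorem of \cite{Wat09}, see also the corrigendum \cite{Wat22}.

\subsection{A cycle in a finite complex}
Fix a weight system $w$ of degree $k\geq2$. Each labelled graph gives a map
\[
u_\Gamma=(\pi_\varepsilon)_{\varepsilon\in\Gamma}\colon C_{2k}\longrightarrow(C_2)^{3k}.
\]
Let $X$ be the union of the images of these maps. It is a compact semialgebraic set of dimension at most $2kd$, and it is invariant under $\cD$. Let $X'\subseteq X$ be the union of the images of $\partial C_{2k}$. Let $X_0\subseteq X'$ be the union of the images of the faces at infinity and of the face on which all $2k$ points collide.

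\begin{lem}\label{lem:cycle}
The class $\sum_\Gamma w(\Gamma)(u_\Gamma)_*[C_{2k}]\in H_{2kd}(X,X';\Q)$ lifts to a class $\xi\in H_{2kd}(X,X_0;\Q)$.
\end{lem}
\begin{proof}
We must show that its boundary vanishes in $H_{2kd-1}(X',X_0;\Q)$. Since $X'$ has dimension at most $2kd-1$, it is enough to check that the multiplicities vanish at generic points. Fix a proper subset $A$ of the vertices with $|A|\geq2$. We show that the contributions of the face $F_A$ cancel.

Let $\Gamma_A$ be the full subgraph of $\Gamma$ on $A$. As $\Gamma$ is connected, some vertex has valence at most two in $\Gamma_A$. On $F_A$, the coordinates of $u_\Gamma$ at edges outside $\Gamma_A$ do not depend on the infinitesimal configuration $(y_a)$. The coordinates at edges of $\Gamma_A$ record the point of collision and the directions of the vectors $y_b-y_a$. There are three cases.

\emph{Degenerate faces.} Suppose that $\Gamma_A$ has an isolated vertex, or that $|A|\geq3$ and $\Gamma_A$ has a univalent vertex. We can move that vertex, freely in the first case and along its edge in the second, without changing $u_\Gamma$. So $u_\Gamma(F_A)$ has dimension less than $2kd-1$, and contributes nothing.

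\emph{Principal faces.} Suppose that $\Gamma_A$ is a single edge. The six graphs in the second property of a weight system give the same map on $F_A$. Their weights sum to zero.

\emph{Hidden faces.} In the remaining case $\Gamma_A$ has a bivalent vertex. Let $c$ be the least one, with neighbours $a$ and $b$, which may coincide. The formula $y_c\mapsto y_a+y_b-y_c$ defines an involution $\iota$ of a dense open subset of $F_A$. It reverses the orientation, because $d$ is odd. It exchanges the vectors $y_c-y_a$ and $y_b-y_c$. Hence $u_\Gamma\iota=u_{\Gamma'}$, where $\Gamma'$ is obtained by exchanging the numbers of the two edges of $\Gamma_A$ at $c$, and reversing either both of them or neither. We have $w(\Gamma')=w(\Gamma)$ and $\Gamma''=\Gamma$, so these contributions cancel in pairs.
\end{proof}

\subsection{Detection in a finite spectrum}
Let $\cP$ be the space of pairs $(\tau,\Phi)$, where $\tau\in\cF$ and $\Phi\colon C_2\to S^{d-1}$ is a continuous extension of $\phi_\tau$. It is based at $(1,\theta)$. The projection $\cP\to\cF$ is a fibration whose base and fibre are small by Example \ref{ex:small}. So $\cP$ is small at every prime.

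Let $Y$ be the homotopy fibre of the map
\[
\cD\longrightarrow\cP,\qquad g\longmapsto(Dg,\theta g).
\]
A point of $Y$ consists of a diffeomorphism $g$ and a path $(\tau_t,\Phi_t)$ from $(1,\theta)$ to $(Dg,\theta g)$. Forgetting $\Phi_t$ defines a map $Y\to\cD^{\mathrm{fr}}$ with small fibre.

\begin{prop}\label{prop:finite}
For all sufficiently large $k$ there are a finite spectrum $Q$ and a map $Y\to\Omega^\infty Q$ which is non-zero on $\pi_{k(d-3)-1}\otimes\Q$.
\end{prop}
\begin{proof}
Let $w$ be a non-zero weight system of degree $k$, and put $N=k(d-3)$ and $S=(S^{d-1})^{3k}$. For $(\tau,\Phi)\in\cP$ we also write $\Phi$ for the product map $(C_2)^{3k}\to S$.

\emph{The spectrum.} Let $\cK\subseteq S$ be the union of $\theta(X)$ and the following sets. For each $\Gamma$ and each non-empty set $A$ of vertices, take the points of $S$ whose coordinates at the edges meeting $A$ agree with those of some point of $\theta u_\Gamma(F_A^\infty)$. The set $\cK$ is compact and semialgebraic.

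We claim that $\dim\cK<\dim S$. For $\theta(X)$ this holds because $2kd<3k(d-1)$. On $F_A^\infty$, the directions of the edges meeting $A$ depend on only $|A|d-1$ parameters. There are at least $3|A|/2$ such edges, and $\tfrac32|A|(d-1)>|A|d-1$. This proves the claim.

For every $(\tau,\Phi)\in\cP$ we have $\Phi(X_0)\subseteq\cK$. For the faces at infinity this holds because $\Phi=\theta$ at infinity. On the face where all points collide at $x$ with infinitesimal configuration $y$, the map $\Phi u_\Gamma$ gives the directions of the configuration $\tau(x)y$, and these lie in $\theta(X)$. Moreover $\theta g(X)=\theta(X)\subseteq\cK$ for all $g\in\cD$.

So for a point of $Y$, the map $(t,c)\mapsto\Phi_t(c)$ from $[0,1]\times X$ to $S$ sends both ends and $[0,1]\times X_0$ into $\cK$. We obtain a based map
\[
f\colon Y\longrightarrow\Map_*(\Sigma(X/X_0),S/\cK)\longrightarrow\Omega^\infty Q,\qquad Q=F(\Sigma(X/X_0),\Sigma^\infty S/\cK).
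\]
Compact semialgebraic pairs can be triangulated, so $Q$ is finite.

\emph{The class.} For $k$ large, $\pi_{N-1}Y\to\pi_{N-1}\cD^{\mathrm{fr}}$ has finite cokernel. By Theorem \ref{thm:watanabe} there is an $x\in\pi_{N-1}Y$ with $\zeta_w(x)\neq0$. Represent $x$ by a smooth family $(g,\tau_t,\Phi_t)$ over $S^{N-1}$ which is constant in $t$ near the ends.

The corresponding bundle $E$ consists of two trivial framed bundles over $N$-discs, joined by the trivial bundle over $S^{N-1}\times[0,1]$. The latter has framing $\tau_t$ and is attached by $g$ at $t=1$. The maps $\theta$ over the discs and $\Phi_t$ over the cylinder fit together to a smooth map $\Phi\colon C_2(E)\to S^{d-1}$. The antisymmetrization of $\Phi^*\vol$ is a propagator. In the formula for $\zeta_w$ we sum with signs over all orientations of the edges, so we may use $\Phi^*\vol$ itself.

Over the two discs, the integrand is pulled back from a form of degree $3k(d-1)>2kd$ on $C_{2k}$, so it vanishes. Therefore
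\[
\zeta_w(x)=\pm\sum_\Gamma w(\Gamma)\int_{S^{N-1}\times[0,1]\times C_{2k}}G_\Gamma^*\vol_S,\qquad G_\Gamma=\Phi_t\circ u_\Gamma .
\]
The source and target of $G_\Gamma$ both have dimension $3k(d-1)$. By the change of variables formula, this sum is the integral over $S$ of the function
\[
\deg(s)=\sum_\Gamma w(\Gamma)\cdot(\text{signed number of points in }G_\Gamma^{-1}(s)).
\]

For almost every $s\in S$, the point $s$ lies outside $\cK$, is a regular value of every $G_\Gamma$, and is not in the image of the boundary of the source. For such $s$, the number $\deg(s)$ is the local degree at $s$ of the image of $[S^{N-1}]\wedge[S^1]\wedge\xi$ under the map
\[
S^{N-1}\wedge\Sigma(X/X_0)\longrightarrow S/\cK
\]
adjoint to $f(x)$. If $f(x)$ had finite order in $\pi_{N-1}Q$, then this map would be zero in rational homology. All these local degrees would vanish, and so would $\zeta_w(x)$. Hence $f(x)$ has infinite order.
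\end{proof}

\subsection{Unbounded torsion}

\begin{thm}\label{thm:main}
Let $H\to\cD$ be a map of based spaces which is surjective on $\pi_i\otimes\Q$ for all large $i$. Then $H$ has no exponent at any prime.
\end{thm}
\begin{proof}
Let $Y_H$ be the homotopy fibre of $H\to\cD\to\cP$. As $\cP$ is small, $Y_H\to Y$ is surjective on rational homotopy groups in high degrees. By Proposition \ref{prop:finite}, there are arbitrarily large $n$ for which some map from $Y_H$ to the infinite loop space of a finite spectrum is non-zero on $\pi_n\otimes\Q$. By Theorem \ref{thm:criterion}, $Y_H$ has no eventual exponent at any prime. By Lemma \ref{lem:small}, neither does $H$.
\end{proof}

\begin{cor}\label{cor:manifolds}
Let $M$ be a compact connected oriented smooth manifold of odd dimension $d\geq5$ with a finite cover that embeds smoothly in $S^d$. Then $\Diff_\partial(M)$ has no exponent at any prime. In particular this holds for $M=D^d$ and $M=S^d$.
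\end{cor}
\begin{proof}
We may take the cover to be connected, of degree $r$ say, and the embedding to preserve orientation. Let $H$ be the universal cover of the identity component of $\Diff_\partial(M)$. Lifting isotopies to the cover and extending them by the identity gives a map $H\to\Diff(S^d)$. Compose it with the projection to $\cD$ given by the standard equivalence $\Diff(S^d)\simeq O(d+1)\times\cD$.

A family of diffeomorphisms supported in a disc in $M$ lifts to $r$ copies of itself, supported in disjoint discs in $S^d$. These discs are all isotopic. So for $i\geq2$ the composite $\pi_i\cD\to\pi_iH\to\pi_i\cD$ is multiplication by $r$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{cor}\label{cor:top}
For odd $d\geq5$, the spaces $\Top(d)$ and $\Top(d)/O(d)$ have no exponent at any prime.
\end{cor}
\begin{proof}
Morlet's theorem gives $\cD\simeq\Omega^{d+1}(\Top(d)/O(d))$, see \cite{BL74}. Since $O(d)$ is small, the result follows from Corollary \ref{cor:manifolds} and Lemma \ref{lem:small}.
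\end{proof}

\begin{rem}\label{rem:even}
The argument needs non-zero weight systems in arbitrarily large degrees. For even $d$ the signs in the definition of a weight system are different, Lie algebras no longer provide examples, and we do not know whether infinitely many exist. We leave the case of even-dimensional discs open.
\end{rem}

\section{Long knots}

\subsection{The stable tower}
Let $d\geq4$, and let $\overline{\Emb}_d$ be the homotopy fibre of the map from $\Emb_\partial(D^1,D^d)$ to the corresponding space of immersions. Its suspension spectrum is a value of an orthogonal functor of the kind studied rationally in \cite{ALV07}. We use the following two results.

Sinha \cite{Sin06} proved that $\overline{\Emb}_d\simeq\Emb_\partial(D^1,D^d)\times\Omega^2S^{d-1}$. He also showed that this space is the totalization of a cosimplicial space $\mathcal{X}^\bullet$, with $\mathcal{X}^n$ equivalent to the configuration space of $n$ points in $\R^d$, and that the homology spectral sequence converges. In particular the map
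\[
H_*(\overline{\Emb}_d;\Q)\longrightarrow\lim_s H_*(\Tot_s\Sigma^\infty\mathcal{X}^\bullet;\Q)
\]
is injective. Turchin \cite{Tur10} proved that the ranks of the homotopy groups of the space of long knots grow at least exponentially. In particular they are non-zero in arbitrarily high degrees.

\begin{thm}\label{thm:knots}
For $d\geq4$, the space $\Emb_\partial(D^1,D^d)$ has no exponent at any prime.
\end{thm}
\begin{proof}
Each stage $\Tot_s\Sigma^\infty\mathcal{X}^\bullet$ is a finite limit of finite spectra, hence is finite. The space $\overline{\Emb}_d$ is a connected $H$-space, so its rational Hurewicz map is injective. Every non-zero rational homotopy class is therefore detected in some stage. Such classes exist in arbitrarily high degrees, so by Theorem \ref{thm:criterion} the space $\overline{\Emb}_d$ has no eventual exponent. The factor $\Omega^2S^{d-1}$ is small, and the result follows.
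\end{proof}

\subsection{Knot exteriors}

\begin{cor}\label{cor:solid}
For $d\geq4$, the group $\Diff_\partial(S^{d-2}\times D^2)$ has no exponent at any prime.
\end{cor}
\begin{proof}
The space $\Emb^{\mathrm{fr}}_\partial(D^1,D^d)$ of framed long knots fibres over $\Emb_\partial(D^1,D^d)$ with small fibre $\Omega O(d-1)$. So it has no exponent. The exterior of the standard arc is $S^{d-2}\times D^2$, and isotopy extension gives a fibre sequence
\[
\Diff_\partial(S^{d-2}\times D^2)\longrightarrow\Diff_\partial(D^d)\longrightarrow\Emb^{\mathrm{fr}}_\partial(D^1,D^d).
\]
The second map is null, because supports can be shrunk into a ball disjoint from the arc. Hence $\Omega\Emb^{\mathrm{fr}}_\partial(D^1,D^d)$ is a retract of the fibre.
\end{proof}

\end{document}
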